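\documentclass[a4paper,10pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[capitalise]{cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}
\crefname{conjecture}{Conjecture}{Conjectures}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\sym}{\mathfrak{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\clamp}{clamp}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\diam}{diam}

\title[The topological B\'ar\'any--Larman conjecture in a fixed dimension]{The topological B\'ar\'any--Larman conjecture fails in a fixed dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
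\keywords{B\'ar\'any--Larman conjecture; colorful Tverberg theorem; topological Tverberg theorem; chessboard complex.}
\subjclass[2020]{Primary 52A35; Secondary 55S91, 55M20}

\begin{document}

\begin{abstract}
The topological B\'ar\'any--Larman conjecture asserts that every continuous map from a join of $d+1$ sets of $r$ points to $\rr^d$ identifies $r$ points from pairwise disjoint faces. We prove that there is an absolute constant $d_0$ such that, for every $d\ge d_0$, the conjecture holds if and only if $r$ or $r+1$ is prime. We also show that for every $e$ there is a single dimension in which color classes of size $r+e$ are too small for almost all $r$.
\end{abstract}

\maketitle

\section{Introduction}

The colorful Tverberg problem asks how many points of each color force $r$ disjoint rainbow simplices to meet. Let $[n]^{*(d+1)}$ be the join of $d+1$ sets of $n$ points, which we call color classes. Denote by $tt(d,r)$ the least $n$ such that every continuous map $[n]^{*(d+1)}\to\rr^d$ takes the same value at $r$ points from pairwise disjoint faces. B\'ar\'any and Larman \cite{BL} conjectured in 1992 that $n=r$ suffices for affine maps. The topological form of their conjecture reads as follows (see \cite{BMZ}).

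\begin{conjecture}[Topological B\'ar\'any--Larman conjecture]\label{conj}
For all $d\ge1$ and $r\ge2$ we have $tt(d,r)=r$.
\end{conjecture}

We decide \cref{conj} for every $r$, in all but finitely many dimensions.

\begin{theorem}\label{thm:main}
There is an absolute constant $d_0$ such that, for all $d\ge d_0$ and $r\ge 2$, we have $tt(d,r)=r$ if and only if $r$ or $r+1$ is prime.
\end{theorem}

The constant $d_0$ does not depend on $r$. Hence, in every dimension $d\ge d_0$, the conjecture fails for a set of values of $r$ of density one. In particular, it cannot be repaired by assuming that $r$ is large compared with $d$.

The paper \cite{BL} contains the affine conjecture in the plane and Lov\'asz's proof for $r=2$. \v{Z}ivaljevi\'c and Vre\'cica \cite{ZV} showed that $tt(d,r)$ is finite. The ``if'' part of \cref{thm:main} is known: it consists of a result of Blagojevi\'c, Matschke, and Ziegler \cite[Cor.~2.3]{BMZ} and a recent result of Sober\'on \cite[Thm.~1]{Sob}.

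\begin{theorem}[Blagojevi\'c, Matschke, Ziegler 2015; Sober\'on 2026]\label{thm:known}
If $p$ is prime, then $tt(d,p-1)=p-1$ and $tt(d,p)=p$ for every $d\ge1$.
\end{theorem}

Sober\'on also gave an affine example showing that the optimal colorful Tverberg theorem of \cite{BMZ}, on which both equalities rest, is false for four parts. That example does not contradict \cref{conj}. See \cite{BB} for a recent account of the problem.

Our method also applies to larger color classes.

\begin{theorem}\label{thm:larger}
For every integer $e\ge0$ there is a number $d(e)$ with the following property. If $r>(e+1)(e+2)$ and none of $r,r+1,\dots,r+e+1$ is a prime power, then $tt(d,r)>r+e$ for all $d\ge d(e)$.
\end{theorem}

For fixed $e$, the hypothesis holds for almost all $r$. If moreover $r+e+2$ is prime, \cref{thm:known} shows that this lower bound is exact.

The counterexamples to the topological Tverberg conjecture \cite{Fri,BFZ19,AKS} turn equivariant maps \cite{Oz} into actual maps with the Whitney trick of Mabillard and Wagner \cite{MW}. That trick needs positive codimension, whereas $[n]^{*(d+1)}$ has dimension $d$. We take a different route. A color class split into two groups lets one coordinate of the image record a quantile of a function on the $r$ coinciding points. We show that a bounded number of such measurements, combined with a fixed-point equation, can locate these points up to one missed point and one spurious point. Thus the map can depend on the configuration that it has to separate. The missed point and the spurious point account for the conditions on $r$ and $r+1$.

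Several ingredients are borrowed. Appending coordinates in order to force equalities is the idea of the constraint method \cite{BFZ14}. We use the collapse of chessboard complexes and the obstruction theory from \cite{BMZ}, and a transfer argument as in \cite{Oz}. The systems of measures in \cref{lem:divisible} resemble the designs of proof complexity \cite{BCEIP}. In \cref{lem:locate}, equalizing intervals is a standard cake-cutting device, and encoding a long search by a map in bounded dimension is in the spirit of \cite{HPV}.

Our maps are not affine, so we do not decide the affine conjecture. The value of $d_0$ given by the proof is enormous. We prove \cref{thm:main} in \cref{sec:main} and \cref{thm:larger} in \cref{sec:larger}.

\section{Proof of \texorpdfstring{\cref{thm:main}}{Theorem 1}}\label{sec:main}

We work with color classes of size $r+e$, so that \cref{sec:larger} can reuse the lemmas. Fix integers $e\ge0$ and $D\ge1$, and put
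\[
C=(e+1)(e+2),\qquad n=r+e,\qquad Z=[n]^{*(D+1)}.
\]
We always assume $r>C$. We write $I=[0,1]$, $t_+=\max(t,0)$, and $\clamp(t)=\min(t_+,1)$. A number is \emph{fractional} if it lies in $(0,1)$.

Give $Z$ the $\ell_1$-distance $|z-z'|$ in barycentric coordinates. Two points lie in disjoint faces exactly when their distance is $2$. A \emph{$q$-configuration} is a set of $q$ points of $Z$ in pairwise disjoint faces. A \emph{configuration} is an $r$-configuration, and $\cC$ is the compact space of all configurations.

For $p\in Z$, let $\kappa_p(z)=(1-2|z-p|)_+$. A \emph{sketch} of a configuration $M$ is a function
\[
\varphi=\sum_{p\in\Lambda}a_p\kappa_p,\qquad a_p\in[0,1],
\]
such that the points of $\Lambda$ lie in pairwise disjoint faces, $|\Lambda\setminus M|\le e+1$, and at least $r-C$ points of $M$ belong to $\Lambda$ with weight $a_p=1$. The function $\varphi$ determines the set $\Lambda(\varphi)$ of points of positive weight, together with their weights. All sketches form a compact subset $\Omega$ of the space $C(Z)$ of continuous real functions on $Z$.

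A continuous map $F:\Omega\times Z\to\rr^D$ is \emph{separating} if $F_\varphi=F(\varphi,\cdot)$ is not constant on $M\cup\Lambda(\varphi)$ whenever $\varphi$ is a sketch of $M$. The main technical statement is the following.

\begin{proposition}\label{prop:reduction}
There is a number $d(e,D)$, independent of $r$, such that if a separating map exists, then $tt(d,r)>r+e$ for all $d\ge d(e,D)$.
\end{proposition}

We first construct separating maps for $e=0$, which is the only step that uses the arithmetic of $r$. The remaining subsections prove \cref{prop:reduction}.

\subsection{Separating maps}\label{sec:separating}

Let $\Delta_q$ be the $q\times q$ chessboard complex. Its faces are the partial injections from a set of $q$ \emph{labels} to a set of $q$ \emph{columns}, and the symmetric group $\sym_q$ permutes the labels. Collapse every facet through its ridge that misses column $q$. As in \cite[Prop.~4.1]{BMZ}, this retracts $\Delta_q$ equivariantly onto a subcomplex $Y$ of dimension $q-2$, in which every top face uses column $q$.

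Let $V=\rr^q/\rr\one$. We identify the sphere $S(V^k)$ with the set of rays of $V^k$. The map $\omega:Y\to S(V)$ that records the weight of each label is well defined, since each face of $Y$ misses a label. Let $\zeta\in H=H^{q-2}(Y;\zz)$ be the pullback of a generator under $\omega$. We twist the action on $H$ by the sign character, so that $\zeta$ is invariant.

\begin{lemma}\label{lem:divisible}
If $q\ge6$ is composite, then $q=t_1t_2t_3$ for positive integers $t_i$ with $\zeta\in t_iH$.
\end{lemma}

\begin{proof}
We show that $\zeta\in tH$ if $t$ divides both $m$ and $\binom m2$ for some $2\le m\le q-2$. This suffices. Indeed, we can take $m=2t$ for any $t$, and $m=t$ for odd $t>1$. We factor $q$ as a product of two proper odd factors, as $2\cdot t$ with $t$ odd, or as $2\cdot2\cdot t$.

It is enough to prove that $\zeta$ vanishes on all $(q-2)$-cycles of $Y$ with coefficients in $\zz/t$. With suitable orientations, a $(q-2)$-cycle of $\Delta_q$ consists of $q$ measures with values in $\zz/t$. The $i$-th measure is defined on the injections whose domain omits only label $i$, and any two measures have the same marginal on their common labels. Thus every partial injection with at most $q-1$ labels has a well-defined mass. Let $E_0$ be the total mass, which is the value of $\zeta$ on a cycle of $Y$. For a column $v$, put
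\[
a_v=E_0-\sum_i\operatorname{mass}(i\mapsto v).
\]
We claim that $a_v=0$ for every such system of measures with $q\ge m+2$.

Suppose first that $q=m+2$. Let $R$ be a set of two or three columns, and let $E_l$ be the sum of the masses of the partial injections with $l$ labels and image in $R$. If we delete $s$ labels, where $1\le s<|R|$, one of the remaining labels must use a column of $R$. Applying inclusion--exclusion and summing over the deleted sets gives
\[
\sum_l(-1)^l\binom{q-l}{s}E_l=0 .
\]
For $|R|=2$ this reads $2E_0-E_1=0$ in $\zz/t$. For $|R|=3$ it gives $2E_0-E_1+E_3=0$ and $E_0-E_3=0$, so $3E_0-E_1=0$. In both cases $\sum_{v\in R}a_v=0$. Subtracting the relation for a pair from the relation for a triple gives $a_v=0$.

If $q>m+2$, restrict the measures to the injections with $1\mapsto u$. This gives a system with $q-1$ labels and columns. The number $a_v$ is the sum over $u\ne v$ of the corresponding numbers for these systems, so the claim follows by induction.

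For a cycle of $Y$, any $q-1$ labels use column $q$. Hence $\operatorname{mass}(i\mapsto q)=-a_q=0$ for every $i$, and therefore $E_0=a_q=0$.
\end{proof}

For $k\ge2$ and $1\le j\le q-1$, let $O_j\subset S(V^k)$ be the set of rays through the vectors $(-\one_S,\one_S,0,\dots,0)$, where $S$ is a set of $j$ labels.

\begin{lemma}\label{lem:avoid}
If $q\ge6$ is composite and $1\le j\le q-1$, there is an $\sym_q$-equivariant map $\beta_j:\Delta_q^{*8}\to S(V^8)\setminus O_j$.
\end{lemma}

\begin{proof}
Let $k\ge2$. The join $Y^{*k}$ and the sphere $S(V^k)$ have the same dimension $N=(q-1)k-1$. The action is free outside the subcomplex $A_k\subset Y^{*k}$ on which at least two labels are unused, and $\dim A_k\le N-2$. The map $\omega^{*k}$ avoids $O_j$ on $A_k$. Indeed, an unused label has the minimal value in all $k$ components, while at a point of $O_j$ no label is minimal in both of the first two components.

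The space $S(V^k)\setminus O_j$ is $(N-2)$-connected. Up to the sign twist, its next homotopy group is $L=\zz[O_j]/\langle\sum_{o\in O_j}o\rangle$. By equivariant obstruction theory \cite[Sec.~II.3]{tD}, the restriction of $\omega^{*k}$ to $A_k$ extends to an equivariant map $Y^{*k}\to S(V^k)\setminus O_j$ if and only if a single class $\mathfrak o_k$ in degree $N$ vanishes. The action on the cells of dimensions $N$ and $N-1$ is free, so $\mathfrak o_k$ lies in the group of coinvariants $(H^{\otimes k}\otimes L)_{\sym_q}$.

First we show that $q\,\mathfrak o_k=0$. Adding increasing multiples of $(\one_{\{1\}},0,\dots,0)$ deforms $\omega^{*k}|_{A_k}$ to a constant map, equivariantly for the stabilizer of label $1$. The deformation avoids $O_j$, because an unused label other than $1$ stays minimal in all components. So $\mathfrak o_k$ restricts to zero on a subgroup of index $q$, and the transfer gives $q\,\mathfrak o_k=0$.

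Next we show that $\mathfrak o_k=\pm\,\mathfrak o_2\otimes\zeta^{\otimes(k-2)}$. Perturb $\omega^{*2}$ equivariantly away from $A_2$ to a map $u$ in general position with respect to $O_j$. Then $u^{-1}(O_j)$ is a finite set of interior points of top faces, near which $u$ is a homeomorphism. The class $\mathfrak o_2$ is the sum of the terms $\pm\sigma_y^*\otimes u(y)$, over one point $y$ from each orbit in $u^{-1}(O_j)$. Here $\sigma_y^*$ is the class dual to the face containing $y$. The join $u*\omega^{*(k-2)}$ agrees with $\omega^{*k}$ on $A_k$ and has the same preimages of $O_j$ as $u$. Near each of them it is the product of a homeomorphism and the cone over $\omega^{*(k-2)}$. Thus each term is multiplied by $\zeta^{\otimes(k-2)}$.

Finally, write $\zeta=t_ic_i$ by \cref{lem:divisible}. Then $\zeta\otimes\zeta=t_i(\zeta\otimes c_i)$. The class $\zeta\otimes c_i$ is invariant, since $\zeta\otimes(gc_i-c_i)=c_i\otimes(g\zeta-\zeta)=0$ for $g\in\sym_q$. Hence $\zeta^{\otimes6}$ is $q$ times an invariant class. Tensoring with an invariant class is a homomorphism on coinvariants, so $\mathfrak o_8=0$. Compose the resulting map with the retraction $\Delta_q^{*8}\to Y^{*8}$.
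\end{proof}

We need some notation for sketches, valid for every $e$. List the weights of $\varphi\in\Omega$ as $a_1\ge a_2\ge\cdots$, followed by zeros, and put $\gamma_j=a_j-a_{j+1}$. These are continuous functions of $\varphi$. Their sum is $1$, and $\gamma_j=0$ unless $r-C\le j\le n+1$. Where $\gamma_j>0$, the $j$ heaviest points form a $j$-configuration $\Lambda_j$ that depends continuously on $\varphi$. We extend any function $G$ on a $q$-configuration $\Lambda$ to all of $Z$ as $\sum_{p\in\Lambda}G(p)\kappa_p$.

\begin{lemma}\label{lem:separating}
If $e=0$, $D=24$, and both $r$ and $r+1$ are composite, then a separating map exists.
\end{lemma}

\begin{proof}
Here $C=2$ and $r\ge8$. Split the $25$ colors of $Z$ into three blocks of eight, indexed by $j\in\{r-2,r-1,r\}$, and one last color. Let $q\in\{r,r+1\}$. The barycentric coordinates of an ordered $q$-configuration $\Lambda$ in block $j$ form a point $x_j$ of the infinite cone over $\Delta_q^{*8}$. Extend the maps of \cref{lem:avoid} homogeneously to this cone, with values in $V^8$.

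For $j<q$, put $G^j_q(\Lambda)=\beta_j(x_j)$. Taking representatives with mean zero, we view this as a function $\Lambda\to\rr^8$. By equivariance it does not depend on the order of $\Lambda$.

It remains to define $G^r_r$. The map $\beta_1$ is not surjective, so it is null-homotopic. It therefore extends to a homogeneous map $\tilde\beta(x,t)$, defined for $t\ge0$, that equals $\beta_1(x)$ for $t=0$ and vanishes only at $(0,0)$. This extension need not be equivariant. Put
\[
G^r_r(\Lambda)=\tilde\beta(x_r,t),\qquad t=\big(\tfrac12-\|x_{r-2}\|_1-\|x_{r-1}\|_1-\|x_r\|_1\big)_+ .
\]
If $t>0$, every point of $\Lambda$ uses a vertex of the last color, and we order $\Lambda$ by these vertices. If $t=0$, the order does not matter. So $G^r_r$ is continuous.

Let $\xi=(1,-1,0,\dots,0)\in\rr^8$. We define $F=(F^{r-2},F^{r-1},F^r)$ by
\[
F^j_\varphi=\gamma_j\Big(\sum_{p\in\Lambda_j}\kappa_p\Big)\xi+\sum_{q\in\{r,r+1\}}\big(\gamma_q-\tfrac12\big)_+\,G^j_q(\Lambda_q).
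\]
Let $\varphi$ be a sketch of $M$. Suppose first that $\gamma_r,\gamma_{r+1}\le\frac12$, and take the least $j$ with $\gamma_j>0$. Either $j<r$, or $j=r$ and $\gamma_{r+1}>0$. In both cases $\Lambda_j$ is a proper subset of $M\cup\Lambda(\varphi)$. The sum $\sum_{p\in\Lambda_j}\kappa_p$ equals $1$ exactly on $\Lambda_j$, so $F^j_\varphi$ is not constant on $M\cup\Lambda(\varphi)$.

Now let $\gamma_q>\frac12$ with $q\in\{r,r+1\}$, and suppose that $F_\varphi$ is constant on $\Lambda_q$. For $j<q$, the vector $\beta_j(x_j)$ is then zero or lies on a ray of $O_j$, so $x_j=0$. If $q=r+1$, all points of $\Lambda_q$ are vertices of the last color, which has only $r$ vertices. If $q=r$, we also get $\tilde\beta(x_r,t)=0$. Then $x_r=0$ and $t=0$, although the formula for $t$ gives $t=\frac12$. Both cases are impossible.
\end{proof}

\subsection{Families with few parameters}

The maps $F_\varphi$ form a family whose dimension grows with $r$. We replace it by a family of bounded dimension, at the price of a fixed-point equation.

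\begin{lemma}\label{lem:slice}
Let $X\subset I^N\times\rr^L$ be a compact semialgebraic set whose fibers over $I^N$ have dimension at most $m$. Suppose there is a continuous map $T:X\to I^N$ with $T(b,v)\ne b$ for all $(b,v)\in X$. Then there are $J\le2m+3$ and a piecewise linear map $\iota:I^J\to I^N$ such that the set $\{(b,v):(\iota(b),v)\in X\}$ also admits such a map, with values in $I^J$.
\end{lemma}

\begin{proof}
It suffices to lower $N$ by one when $N\ge2m+4$. We may assume that $T$ is polynomial, takes values in the open cube, and satisfies $\|T(b,v)-b\|_\infty\ge\eta>0$ on $X$. Write $b=(b',b_N)$ and $T=(T',T_N)$. Let $X_\pm$ be the subsets of $X$ defined by $\pm(b_N-T_N)\ge\eta$.

The pairs $(x_+,x_-)\in X_+\times X_-$ with the same $b'$ form a semialgebraic set of dimension at most $(N-1)+2(m+1)<2(N-1)$. So there are arbitrarily small vectors $w_+,w_-\in\rr^{N-1}$ such that no such pair satisfies
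\[
b'=T'(x_+)+w_+=T'(x_-)+w_- .
\]
Let $T'':X\to I^{N-1}$ be a continuous map within distance less than $\eta$ of $T'$ that equals $T'+w_\pm$ on $X_\pm$. The solutions of $T''=b'$ lie in $X_+\cup X_-$. The solutions in $X_+$ and those in $X_-$ have disjoint compact projections $B_+,B_-\subset I^{N-1}$.

Choose a piecewise linear function $f:I^{N-1}\to I$ that is $0$ on $B_+$ and $1$ on $B_-$. Since $b_N>0$ on $X_+$ and $b_N<1$ on $X_-$, no solution lies over the graph of $f$. Take $\iota(b')=(b',f(b'))$ and the map $T''$.
\end{proof}

\begin{lemma}\label{lem:family}
Suppose a separating map exists. Then there are $J\le2(D+C+e+1)+3$, a piecewise linear map $g:I^J\times Z\to\rr^D$, and a continuous map $\Psi:I^J\times C(Z)\to I^J$ with the following property. If $\varphi$ is a sketch of $M$ and $g_b=g(b,\cdot)$ is constant on $M\cup\Lambda(\varphi)$, then $\Psi(b,\varphi)\ne b$.
\end{lemma}

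\begin{proof}
By compactness, any map close enough to a separating map $F$ is separating. Using a partition of unity, approximate $F_\varphi$ by $f_{T(\varphi)}$, where $T:\Omega\to I^N$ is continuous and $f_b=\sum_{i=1}^N b_iF_{\varphi_i}$ for finitely many sketches $\varphi_i$. By the Stone--Weierstrass theorem we may assume that $T=T_0\circ\ev$, where $T_0$ is continuous and $\ev(\varphi)\in\rr^L$ lists the values of $\varphi$ at finitely many points.

Now replace $f$ by a close piecewise linear map $I^N\times Z\to\rr^D$ with generic values at the vertices. Since $\dim Z=D$, the map $(b,z)\mapsto(b,f_b(z))$ is injective on each simplex. Hence every $f_b$ is finite-to-one.

Let $X$ be the set of pairs $(b,\ev(\varphi))$ such that $\varphi$ is a sketch of some $M$ and $f_b$ is constant on $M\cup\Lambda(\varphi)$. This set is compact and semialgebraic, and $T_0(v)\ne b$ for all $(b,v)\in X$. Given $b$ and the constant value in $\rr^D$, there are finitely many choices for $M$ and $\Lambda(\varphi)$. At most $C+e+1$ weights differ from $1$. So the fibers of $X$ have dimension at most $D+C+e+1$.

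Apply \cref{lem:slice} and put $g_b=f_{\iota(b)}$. Extend the resulting map to $I^J\times\rr^L$ by Tietze's theorem, and compose it with $\ev$ to obtain $\Psi$.
\end{proof}

\subsection{Protocols}

Let $s$ be an integer with $e+1\le s\le r-1$. A number $y$ is an \emph{$s$-quantile} of $h:Z\to\rr$ on a configuration $M$ if
\[
\#\{z\in M:h(z)>y\}\le s\qquad\text{and}\qquad\#\{z\in M:h(z)<y\}\le n-s .
\]
The second condition says that $h\ge y$ at $s-e$ or more points of $M$. Every quantile lies between the minimum and the maximum of $h$ on $M$.

A \emph{protocol} consists of
\begin{itemize}
\item a compact contractible polyhedron $W$ of \emph{states},
\item continuous \emph{queries} $h_1,\dots,h_Q:W\times Z\to\rr$, with \emph{thresholds} $s_i\in\{e+1,\dots,r-1\}$, and
\item a continuous \emph{update} $T:W\times\rr^Q\to W$.
\end{itemize}
Its \emph{size} is $\dim W+Q$. A vector $y\in\rr^Q$ is an \emph{answer} for $M$ at the state $w$ if each $y_i$ is an $s_i$-quantile of $h_i(w,\cdot)$ on $M$. If in addition $T(w,y)=w$, we call $(w,y)$ a \emph{run} on $M$. We will use that compact contractible polyhedra are absolute retracts.

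\begin{lemma}\label{lem:realize}
Consider a protocol of size at most $c$ and a continuous map $g:W\times Z\to\rr^D$. Suppose there is no configuration $M$ with a run $(w,y)$ such that $g(w,\cdot)$ is constant on $M$. Then $tt(d,r)>n$ for all $d$ exceeding a bound that depends only on $c$, $D$, and $e$.
\end{lemma}

\begin{proof}
Put $k=2c+1$, embed $W$ in $[0,\infty)^k$, and choose a retraction $\rho:\rr^k\to W$. Split the vertices of $Z$ into $B\le(D+1)(2e+3)$ groups of size at most $r-e-2$. Let $\theta_i(z)$ be the total weight of $z$ on the $i$-th group. Then $\sum_i\theta_i=1$, and each $\theta_i$ vanishes at $e+2$ or more points of every configuration.

Write $h=(h_1,\dots,h_Q)$. For $z\in Z$, $t\in\rr^Q$, and $u,v_1,\dots,v_B\in\rr^k$, define in this order
\begin{align*}
\tilde w&=\rho(v_1+\dots+v_B), & y&=t+h(\tilde w,z), & w&=u+T(\tilde w,y),\\
v_i'&=v_i-\theta_i(z)\rho(w), & x&=g(\rho(w),z).
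\end{align*}
With $G=Q+(B+1)k$, this gives a continuous map
\[
f_0:Z\times\rr^G\to\rr^D\times\rr^G,\qquad f_0(z,t,u,v)=(x,y,w,v').
\]
The difference between $f_0(z,t,u,v)$ and $(0,t,u,v)$ is bounded.

Add a color class of $n$ vertices for each of the $G$ coordinates of $(t,u,v)$, and give signs to its vertices. The color of $t_i$ has $s_i$ negative vertices. Every other new color has $e+1$ negative vertices. All remaining vertices are positive. Each color has at most $r-1$ vertices of each sign.

Let $d=D+G$, so that $Z*[n]^{*G}=[n]^{*(d+1)}$. A point of this join with weight $\lambda>0$ on $Z$ determines a point $z\in Z$ and a vector $(t,u,v)$, obtained by dividing its signed weights on the new colors by $\lambda$. Apply $f_0$, followed by the homeomorphism $\xi\mapsto\xi/(1+\|\xi\|)$ onto the open unit ball. The result extends continuously to the points with $\lambda=0$, each of which goes to the unit vector in the direction of its signed weights. Call this map $f$.

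Suppose that $r$ points from pairwise disjoint faces have the same image under $f$. They cannot all use vertices of one sign in one new color, so the image is not on the unit sphere. Their $z$-components therefore form a configuration $M$, and they share the values $x,y,w,v'$.

For each of these points we have $v_i=v_i'+\theta_i(z)\rho(w)$, where $\rho(w)\ge0$. If a coordinate of $v'_i$ were positive, all $r$ points would use positive vertices of the corresponding color. If it were negative, at least $e+2$ points would use negative vertices. Hence $v'=0$, and so $\tilde w=\rho(w)$ for all the points. Now $u=w-T(\rho(w),y)$ is also common to all of them, which forces $u=0$. Thus $w\in W$ and $T(w,y)=w$.

Finally, $t_i=y_i-h_i(w,z)$ is negative for at most $s_i$ points and positive for at most $n-s_i$ points. So $(w,y)$ is a run on $M$, and $g(w,\cdot)$ equals $x$ on $M$. This contradiction shows that $tt(d,r)>n$. Adding unused queries gives the same conclusion in all larger dimensions.
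\end{proof}

\subsection{Locating a configuration}\label{sec:locate}

Let $\cT$ be a triangulation subdividing $Z$, with mesh less than $\frac12$ and vertices numbered $1,\dots,N$. Let $U$ be an open neighborhood of its $(D-1)$-skeleton. Choose a continuous map $Z\to Z$ that sends each simplex $\sigma$ of $\cT$ into itself and sends $\sigma\setminus U$ to one vertex. Composing it with the barycentric coordinates of $\cT$ gives a map $\pi:Z\to\rr^N$. For a configuration $M$, put
\[
\pi(M)=\sum_{z\in M}\pi(z)\in I^N .
\]
Fix an integer $m$, and call $M$ \emph{tame} if at most $m$ of its points lie in $U$. In that case $\pi(M)$ has at most $(D+1)m$ fractional coordinates.

Our goal is a protocol of bounded size that estimates $\pi(M)$. The first lemma turns a bound on ambiguity into a continuous estimate.

\begin{lemma}\label{lem:decode}
Let $X$ be a metric space, and let $\cG\subset\cG'\subset X\times\cC$, where $\cG$ is compact and $\cG'$ is open. Let $\Phi:X\times\rr^N\to\rr$ be continuous, and convex in the second variable. Suppose that $\Phi(x,\pi(M)-\pi(M'))<E$ whenever $(x,M),(x,M')\in\cG$. Then there is a continuous map $\nu:X\to\conv\pi(\cC)$ such that, for all $(x,M)\in\cG$, we have $\Phi(x,\pi(M)-\nu(x))<E$ and $\nu(x)$ is a convex combination of vectors $\pi(M')$ with $(x,M')\in\cG'$.
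\end{lemma}

\begin{proof}
For $x_0\in X$, choose $M_0$ with $(x_0,M_0)\in\cG$, or any $M_0$ if there is none. By compactness, all pairs $(x,M)\in\cG$ with $x$ near $x_0$ satisfy $(x,M_0)\in\cG'$ and $\Phi(x,\pi(M)-\pi(M_0))<E$. Combine the vectors $\pi(M_0)$ with a partition of unity.
\end{proof}

The second lemma uses quantiles to count.

\begin{lemma}\label{lem:count}
For all $m$, $K'$, and $\eps>0$ there is $c=c(e,m,K',\eps)$ such that the following holds for $r\ge c$. Let $h:W\times Z\to I$ be continuous, and suppose each $h(w,\cdot)$ is fractional at no more than $K'$ points of any tame configuration. Then we can add at most $c$ queries and at most $c$ state variables, each ranging over an interval and having its own update, with the following property. If two tame configurations $M,M'$ have a common answer at a state over $w$, and the updates fix the new variables, then
\[
\Big|\sum_{z\in M}h(w,z)-\sum_{z\in M'}h(w,z)\Big|<e+1+\eps .
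\]
\end{lemma}

\begin{proof}
We omit $w$ from the notation. For a vertex $v$ of the first color, let $a_v(z)=\clamp(z_v/\eta)$, where $z_v$ is the barycentric coordinate of $z$ at $v$. Take $\eta>0$ so small that every point outside $U$ has $a_v=1$ for some $v$. Each point has at most one nonzero $a_v$, and each $a_v$ is nonzero at no more than one point of a configuration. Call $v$ \emph{defective} for $M$ if no point of $M$ has $a_v=1$. A tame configuration has at most $e+m$ defective vertices.

Let $L$ be a large integer depending on $e,m,K',\eps$. Split the first color into $L$ groups of nearly equal size. For $1\le l\le L$, put $h^l=\clamp(Lh-l+1)$. The average of the $h^l$ is $h$, and at each point at most one of them is fractional.

Fix $l$ and a group $G=\{v_1,\dots,v_k\}$, and put $a_G=\sum_{v\in G}a_v$. For each multiple $s$ of $\lfloor n/(2L)\rfloor$ in $[e+1,r-1]$, add a variable $t\in[0,k]$ and the query
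\[
f_t=(1-a_G)h^l+\sum_{i=1}^k\clamp(t-i+1)\,a_{v_i}
\]
with threshold $s$. If $y$ is its answer, update $t$ to the point of $[0,k]$ nearest to $t+\frac12-y$. In total we add at most $4L^3$ queries and as many variables.

Let $X(M)=\sum_{z\in M}(1-a_G(z))h^l(z)$. Let $b(M)$ be the number of defective vertices in $G$ plus the number of points of $M$ at which $h^l$ is fractional. The number of points of $M$ with $f_t\ge\frac12$ differs by at most $2b(M)$ from
\begin{equation}\label{eq:count}
X(M)+\#\{i\le k:t-i+1\ge\tfrac12\}.
\end{equation}
Indeed, a defective vertex causes an error of at most $2$, a fractional value causes an error of at most $1$, and all other contributions are exact. The same holds if both inequalities are strict.

We have $b(M)\le e+m+K'$. So, for large $r$, some multiple $s$ of $\lfloor n/(2L)\rfloor$ satisfies
\[
X(M)+2b(M)+e<s<X(M)+k-2b(M).
\]
The right-hand side is at most $r$ by \eqref{eq:count} with $t=k$, so $s$ is one of our thresholds. Consider its variable $t$ and its answer $y$. If $y>\frac12$, then $t=0$, since the update fixes $t$. But then fewer than $s-e$ points of $M$ have $f_t\ge\frac12$, which is impossible. If $y<\frac12$, then $t=k$ and more than $s$ points have $f_t>\frac12$, which is also impossible. Hence $y=\frac12$.

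For both $M$ and $M'$, at least $s-e$ points now have $f_t\ge\frac12$, and at most $s$ points have $f_t>\frac12$. The strict and weak versions of \eqref{eq:count} differ by at most $1$. Therefore
\[
|X(M)-X(M')|\le e+1+2b(M)+2b(M').
\]
Average this over the $L^2$ pairs $(G,l)$. The average of $b(M)$ is at most $(e+m+K')/L$. The average of $X(M)$ exceeds $(1-\frac1L)\sum_{z\in M}h(z)$ by a number in $[0,m/L]$. The same is true for $M'$, so the lemma follows when $L$ is large.
\end{proof}

\begin{lemma}\label{lem:locate}
Let $0<\eps<1$, and let $\cS\subset\cS'\subset I^J\times\cC$, where $\cS$ is compact and $\cS'$ is open. Suppose that $M$ is tame for all $(b,M)\in\cS$. Then there are a compact contractible polyhedron $W$, queries $h_1,\dots,h_Q$ on $W\times Z$, and continuous maps
\[
T:I^J\times W\times\rr^Q\to W,\qquad\nu:I^J\times W\times\rr^Q\to\rr^N
\]
with the following property. If $(b,M)\in\cS$, the vector $y$ is an answer for $M$ at $w$, and $T(b,w,y)=w$, then
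\begin{enumerate}
\item[(i)] $\nu(b,w,y)$ is a convex combination of vectors $\pi(M')$ with $(b,M')\in\cS'$, and
\item[(ii)] $\|\pi(M)-\nu(b,w,y)\|_1\le2(e+1)+\eps$.
\end{enumerate}
Moreover, there is $c=c(e,D,m,\eps)$ such that $\dim W+Q\le c$ whenever $r\ge c$.
\end{lemma}

\begin{proof}
We begin with the case $r<c$, where no bound on the size is claimed. Suppose $|M\setminus M'|\ge e+2$. A continuous function that is $1$ on $M\setminus M'$ and $0$ on $M'$ has no common $(e+1)$-quantile on $M$ and $M'$. This remains true for nearby pairs. By compactness, finitely many such queries distinguish all pairs with $\|\pi(M)-\pi(M')\|_1\ge2(e+1)+\eps$. Let $W$ be a point, and apply \cref{lem:decode} with the $\ell_1$-norm as $\Phi$.

Now let $r$ be large. The state will contain a guess for an initial segment of $\pi(M)$. The update corrects the guess, lengthens the segment if the guess is good, and shortens it otherwise. Put
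\begin{gather*}
E=e+1+\tfrac\eps4,\qquad R=2e+3,\qquad K=(D+1)m+1+3R,\\
\theta=K+R+1,\qquad S=2K+\theta+R+1,\qquad P=\lceil8S\theta/\eps\rceil .
\end{gather*}
We view vectors of $\rr^N$ as step functions on $[0,N]$, constant on each unit interval. Products and minima of vectors are taken coordinatewise.

\smallskip
\emph{States.} For $\tau\in[0,N]$, let $\chi_\tau$ be the vector with coordinates $\clamp(\tau-i+1)$. Let $\Sigma$ be the $K$-skeleton of the cube $I^N$, that is, the set of vectors with at most $K$ fractional coordinates. Put
\[
W_0=\{(\tau,\min(\mu,\chi_\tau)):\tau\in[0,N],\ \mu\in\Sigma\}.
\]
This is a compact polyhedron of dimension at most $K+1$. For $\tau'\le\tau$, the \emph{truncation} of $(\tau,\mu)\in W_0$ at $\tau'$ is the point $(\tau',\min(\mu,\chi_{\tau'}))\in W_0$. Truncation contracts $W_0$ to $(0,0)$.

A state contains a point $(\tau,\mu)\in W_0$ and a point $\ell$ of the simplex $\{\ell\in\rr^P_{\ge0}:\sum_a\ell_a=N\}$. The point $\ell$ cuts $[0,N]$ into consecutive intervals $A_1,\dots,A_P$ of lengths $\ell_1,\dots,\ell_P$.

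\smallskip
\emph{Queries.} For any two subfamilies of these intervals, with unions $A$ and $A'$, consider the linear functional
\begin{equation}\label{eq:functional}
v\longmapsto\int_A(1-\mu)\chi_\tau v+\int_{A'}\mu\chi_\tau v .
\end{equation}
Its coefficients lie in $[0,1]$, and at most $K+P+2$ of them are fractional. Its composition with $\pi$ is therefore fractional at no more than $m+K+P+2$ points of a tame configuration. Apply \cref{lem:count} to each of these $4^P$ functions, with $\eps/4$ in place of $\eps$. This completes the definition of $W$ and of the queries, and $\dim W+Q$ is bounded as required.

Let $\cG$ be the set of pairs $((b,w,y),M)$ such that $(b,M)\in\cS$, the vector $y$ is an answer for $M$ at $w$, and the variables from \cref{lem:count} are fixed by their updates. Let $\cG'$ be defined by $(b,M)\in\cS'$. Apply \cref{lem:decode}, taking as $\Phi$ the largest absolute value of the functionals \eqref{eq:functional}. We obtain a map $\nu$ that satisfies (i). Write
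\begin{gather*}
x=\chi_\tau\pi(M),\qquad\hat x=\chi_\tau\nu,\qquad v=x-\hat x,\\
u=(1-\mu)x+\mu(1-x),\qquad\hat u=(1-\mu)\hat x+\mu(1-\hat x).
\end{gather*}
The vectors $\hat x$ and $\hat u$ depend only on $(b,w,y)$. On $\cG$ we have
\begin{equation}\label{eq:variation}
\sum_{a=1}^P\Big(\Big|\int_{A_a}(1-\mu)v\Big|+\Big|\int_{A_a}\mu v\Big|\Big)\le2E,
\end{equation}
because the positive integrals add up to one of the functionals \eqref{eq:functional} at $\pi(M)-\nu$, and so do the negative ones. In particular, $\|u\|_1$ and $\|\hat u\|_1$ differ by at most $2E\le R$.

\smallskip
\emph{Updates.} Update $\ell$ to the point of its simplex nearest to $\ell-(\int_{A_a}\hat u)_{a=1}^P$.

Let $\mu^*=\clamp(3\hat x-1)$, taken coordinatewise. On the closed set of triples $(b,w,y)$ where $\mu^*\in\Sigma$, put $T_1=(N,\mu^*)\in W_0$. Extend $T_1$ continuously to all triples, with values in $W_0$, and let $\tau_1$ be its first coordinate. Update $(\tau,\mu)$ to the truncation of $T_1$ at
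\[
\min\big(\tau_1,\ (\tau+\theta-\|\hat u\|_1)_+\big).
\]

\smallskip
\emph{Fixed points.} Suppose that $(b,M)\in\cS$, that $y$ is an answer for $M$ at $w$, and that $T(b,w,y)=w$. If $\|\hat u\|_1>\theta$, then $\tau>0$, since $\hat u=0$ for $\tau=0$. The update would then decrease $\tau$. Hence $\|\hat u\|_1\le\theta$ and $\|u\|_1\le\theta+R$. In a coordinate where neither $\mu$ nor $x$ is fractional, $u$ is $0$ or $1$. So $u$ has at most $S$ nonzero coordinates.

Since $\ell$ is fixed, every interval of positive length minimizes $\int_{A_a}\hat u$. It follows that $\int_{A_a}\hat u\le\theta/P$ for all $a$.

We compare $\int_{A_a}|v|$ with the $a$-th term of \eqref{eq:variation}. Note that
\[
(1-\mu)v=(1-\mu)x-(1-\mu)\hat x,\qquad\mu v=\mu(1-\hat x)-\mu(1-x).
\]
If $A_a$ lies in one unit interval, or if $u=0$ almost everywhere on $A_a$, then neither function changes sign on $A_a$, and the two quantities are equal. There are at most $2S$ other intervals. For these we use the inequality $\int|f-f'|\le|\int(f-f')|+2\int f'$, valid for $f,f'\ge0$. It shows that $\int_{A_a}|v|$ exceeds the $a$-th term by at most $2\int_{A_a}\hat u$. Therefore
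\begin{equation}\label{eq:refined}
\|x-\hat x\|_1\le2E+4S\theta/P\le2(e+1)+\eps\le R .
\end{equation}

By \eqref{eq:refined}, all but at most $K$ coordinates $i$ satisfy $x_i,(\chi_\tau)_i\in\{0,1\}$ and $|x_i-\hat x_i|\le\frac13$. In these coordinates $\mu^*_i=x_i$. Thus $\mu^*\in\Sigma$ and $T_1=(N,\mu^*)$. As the state is fixed, $\mu=\min(\mu^*,\chi_\tau)$. So $u$ vanishes in these coordinates, and $\|\hat u\|_1\le K+R<\theta$. The update would now increase $\tau$ unless $\tau=N$. Hence $\tau=N$, and \eqref{eq:refined} is (ii).
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of \cref{prop:reduction}]
Take $J$, $g$, and $\Psi$ from \cref{lem:family}, and put $m=D+J$. Choose $\eps>0$, depending only on $e$, so small that the numbers
\[
E=e+1+\eps,\qquad\alpha=\frac{E}{e+2},\qquad\alpha'=\alpha+\eps
\]
satisfy $\alpha'<1$ and $E/(1-\alpha')<C+1$. This is possible because the last quotient equals $C$ at $\eps=0$. Note that $\alpha>\frac12$.

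For small $\delta>0$, take a triangulation $\cT$ of mesh less than $\delta$. Consider the tuples $(b,z_0,\dots,z_m)$, where $b\in I^J$ and the $z_i$ are points of the $(D-1)$-skeleton of $\cT$ in pairwise disjoint faces of $Z$. They form a semialgebraic set of dimension at most $J+(m+1)(D-1)=mD-1$. For each tuple, the equations
\[
(g_b+\lambda)(z_0)=\dots=(g_b+\lambda)(z_m)
\]
impose $mD$ independent conditions on a map $\lambda:Z\to\rr^D$ that is linear in the barycentric coordinates of $Z$. So there is such a map $\lambda$, with $\|\lambda\|<\delta$ on $Z$, for which no tuple satisfies the equations. By compactness, this remains true if we replace the skeleton by a small open neighborhood $U$. Thus every configuration on which some $g_b+\lambda$ is constant is tame. Apply \cref{lem:locate} with
\[
\cS=\{(b,M):g_b+\lambda\text{ is constant on }M\},\qquad\cS'=\{(b,M):\diam g_b(M)<3\delta\}.
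\]

For a vertex $p$ of $\cT$, let $\nu[p]$ be the sum of the coordinates of $\nu$ at the vertices within distance $2\delta$ of $p$. Define
\[
\psi=\max_p\ \clamp\Big(\frac{\nu[p]-\alpha}{\alpha'-\alpha}\Big)\,\kappa_p\ \in C(Z).
\]
We obtain a protocol with state space $I^J\times W$ by updating $b$ to $\Psi(b,\psi)$. We claim that, for some $\delta$, this protocol and the maps $g_b+\lambda$ satisfy the hypothesis of \cref{lem:realize}. The claim proves the proposition. Indeed, for large $r$ the size of the protocol is bounded in terms of $e$ and $D$, and only finitely many values of $r$ remain.

Suppose the claim is false. Then for every small $\delta$ there is a run on a configuration $M$ with $(b,M)\in\cS$. We show that $\psi$ is close to a sketch of $M$. The vectors $\pi(M)$ and $\nu$ both have coordinate sum $r$. By (ii), the positive and negative parts of their difference each have sum at most $E$.

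Call a vertex $p$ \emph{heavy} if $\nu[p]>\alpha$. In the convex combination (i), the configurations with a point within $3\delta$ of a heavy vertex have total coefficient greater than $\frac12$. So for any two heavy vertices, a single configuration $M'$ with $\diam g_b(M')<3\delta$ has a point within $3\delta$ of each. This has two consequences. First, the diameter of the image of the heavy vertices under $g_b$ tends to $0$ with $\delta$. Second, two heavy vertices are at distance at most $6\delta$ or at least $2-6\delta$. They therefore form clusters of diameter at most $6\delta$.

Represent each cluster by a point of $M$ within $3\delta$ of one of its members if there is one, and by any member otherwise. Let $\Lambda$ be the set of representatives. Give each of them the largest coefficient that a member of its cluster has in the definition of $\psi$, and call this weight $a_p$. Then $\psi$ is within $18\delta$ of $\max_{p\in\Lambda}a_p\kappa_p$.

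Each point of $\Lambda\setminus M$ accounts for mass greater than $\alpha$ of $\nu$ outside the support of $\pi(M)$, and these masses are disjoint. Since $(e+2)\alpha=E$, we get $|\Lambda\setminus M|\le e+1$. Next, for $z\in M$ take a vertex $p$ in the support of $\pi(z)$. If $\nu[p]\ge\alpha'$, then $z\in\Lambda$ and $a_z=1$. Otherwise the support of $\pi(z)$ contributes more than $1-\alpha'$ to the positive part of $\pi(M)-\nu$. By the choice of $\eps$, this happens for at most $C$ points of $M$.

Now let $\delta\to0$ along a sequence for which $b$, $M$, $\Lambda$, and the weights converge. In the limit, the points of $\Lambda$ have pairwise distance $2$, so $\psi$ converges to a sketch $\varphi$ of $M$. The map $g_b$ is constant on $M$ and on $\Lambda$, and these sets meet because $r>C$. By continuity, $\Psi(b,\varphi)=b$. This contradicts \cref{lem:family}.
\end{proof}

\begin{proof}[Proof of \cref{thm:main}]
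Let $d_0=d(0,24)$. If $r$ or $r+1$ is prime, then $tt(d,r)=r$ by \cref{thm:known}. Otherwise \cref{lem:separating} gives a separating map with $e=0$ and $D=24$. By \cref{prop:reduction}, $tt(d,r)>r$ for all $d\ge d_0$.
\end{proof}

\section{Counterexamples with larger color classes}\label{sec:larger}

For $e>0$ we replace the chessboard computation by the following result \cite[Thm.~2.2]{AKS}.

\begin{theorem}[Avvakumov, Karasev, Skopenkov 2023]\label{thm:AKS}
If $q$ is not a prime power and $X$ is a finite complex with a free action of $\sym_q$, then there is an $\sym_q$-equivariant map from $X$ to the complement of the diagonal $\{(x,\dots,x):x\in\rr^2\}$ in $(\rr^2)^q$.
\end{theorem}

\begin{proof}[Proof of \cref{thm:larger}]
Take $D=3$. For each $q$ with $r\le q\le n+1$, apply \cref{thm:AKS} to the complex of ordered $q$-configurations in $Z$. This assigns to every $q$-configuration $\Lambda$ a nonconstant function $G_q(\Lambda):\Lambda\to\rr^2$ that depends continuously on $\Lambda$. With the notation of \cref{sec:separating}, define
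\[
F_\varphi=\Big(\varphi,\ \sum_{q=r}^{n+1}\gamma_q\,G_q(\Lambda_q)\Big):Z\to\rr^3 .
\]
Let $\varphi$ be a sketch of $M$, and suppose that the first coordinate is constant on $M\cup\Lambda(\varphi)$. Some point of $M$ has weight $1$, so the constant is $1$. It follows that $M\subset\Lambda(\varphi)$ and that all points of $\Lambda(\varphi)$ have weight $1$. Thus $\gamma_q=1$ for $q=|\Lambda(\varphi)|$, and $r\le q\le n+1$. The last two coordinates of $F_\varphi$ then equal $G_q(\Lambda(\varphi))$, which is not constant on $\Lambda(\varphi)$. So $F$ is separating, and \cref{prop:reduction} proves the theorem with $d(e)=d(e,3)$.
\end{proof}

\subsection*{Disclosure of AI use}
The proofs and the text of this manuscript were produced by a language model. No step relies on a computer calculation.

\end{document}
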